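\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{A power saving for the cop number in terms of the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

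\begin{abstract}
The known upper bounds on the cop number $c(G)$ of a connected graph in terms of its genus $g$ are linear in $g$. We prove that $c(G)=O(g^{1-\eps})$ for an absolute constant $\eps>0$. In particular, Schr\"oder's conjecture $c(G)\leq g+3$ holds for all large $g$. We also prove that every connected graph on $n$ vertices has cop number $O(\sqrt n\log n)$. For graphs of average degree at least seven this gives $c(G)=O(\sqrt g\log g)$, with the exponent conjectured by Mohar.
\end{abstract}

\maketitle

\section{Introduction}

In the game of \emph{cops and robbers}, which goes back to Quilliot \cite{Q78}, Nowakowski and Winkler \cite{NW83}, and Aigner and Fromme \cite{AF84}, a team of cops pursues a robber on a connected graph $G$. The cops pick their starting vertices, the robber picks his, and then the two sides take turns in full view of each other. On a turn, every piece of the side to play either stays where it is or moves along an edge. The cops win if one of them ever shares a vertex with the robber. The \emph{cop number} $c(G)$ is the least number of cops who can force a win.

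The central problem in the area is Meyniel's conjecture that $O(\sqrt n)$ cops suffice on $n$ vertices. For more than a decade the best bound was of the form $n^{1-o(1)}$ \cite{FKL12,LP12,SS11}. Very recently Erde \cite{E26} proved the bound $O(n^{3/4}\log n)$, and he reports that Geneson obtained essentially the same result independently.

Our subject is the corresponding problem for the orientable genus $g(G)$. Let
\[
c(g):=\max\{c(G)\mid G\text{ connected},\ g(G)\leq g\}.
\]
Aigner and Fromme \cite{AF84} showed that $c(0)=3$, and Lehner \cite{L21} that $c(1)=3$. In general, Quilliot \cite{Q85} proved $c(g)\leq 2g+3$. Schr\"oder lowered this to $\lfloor 3g/2\rfloor+3$ and proposed that one cop per handle should be enough.

\begin{conj}[Schr\"oder \cite{S01}]\label{c:schroeder}
$c(g)\leq g+3$ for all $g$.
\end{conj}

The next improvement came from an auxiliary game played on the surface.

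\begin{theorem}[Bowler, Erde, Lehner and Pitz \cite{BELP21}]\label{t:belp}
$c(g)\leq \frac{4g}{3}+\frac{10}{3}$ for all $g$.
\end{theorem}

Erde and Lehner \cite{EL21} later announced the bound $(3-\sqrt3+o(1))g\approx1.268g$, which is the strongest that we know of. All of these arguments cut the surface along guarded geodesics until the robber's territory is simple. Whether $c(g)$ is sublinear has remained open, see \cite{BEHJMR26}. Our main result shows that it is, with a polynomial saving.

\begin{theorem}\label{t:main}
There are absolute constants $\eps,C>0$ such that, for all $g\geq1$,
\[
c(g)\leq Cg^{1-\eps}.
\]
\end{theorem}

Hence Conjecture \ref{c:schroeder} is true for all sufficiently large $g$. The same bound holds for non-orientable genus, because connected graphs of non-orientable genus $g$ have cop number at most $c(g-1)$ \cite{CFJT14}.

The proof builds on the method of Erde \cite{E26}. Against a random robber, his cop predicts the robber's future path and walks backwards along it. An entropy estimate, averaged over the meeting time, bounds her chance of success, and a greedy choice of such cops defeats every robber. We use all three of these ideas. However, the genus bounds neither the number of vertices nor the diameter, so we can only predict the robber's position roughly. A rough prediction is enough to catch him if few of the geodesics that cut up the surface pass nearby. It is of no use in the \emph{crowded} places where many do, and he may spend nearly all of his time there.

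To overcome this, we block a polynomially small random part of the crowded region and replace time by a \emph{clock} that depends on the robber's walk. The clock runs so unevenly that a constant proportion of its ticks find him in uncrowded places. It is nevertheless regular enough for a cop to walk from one prediction to the next. This handles the largest scale on which the graph has substantial genus, and induction on the genus handles the rest.

Our $\eps$ is extremely small, and the truth is expected to be much better. Mohar \cite{M08} showed that $c(g)\geq g^{1/2-o(1)}$ and conjectured that this is the right order, see also \cite{BM20}.

\begin{conj}[Mohar \cite{M08}]\label{c:mohar}
$c(g)=g^{1/2+o(1)}$.
\end{conj}

We do not settle Conjecture \ref{c:mohar}, nor Conjecture \ref{c:schroeder} for small $g$. Conjecture \ref{c:mohar} implies that cubic graphs have cop number at most $n^{1/2+o(1)}$, which was itself not known. By a different and much shorter argument we prove this for all graphs, and so obtain Meyniel's conjecture up to one logarithm.

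\begin{theorem}\label{t:meyniel}
Every connected graph $G$ on $n\geq2$ vertices satisfies $c(G)=O(\sqrt n\log n)$.
\end{theorem}

This gives Mohar's bound whenever $g(G)\geq n^{1-o(1)}$, for example in the following case.

\begin{cor}\label{c:dense}
A connected graph of genus $g$ and average degree at least $7$ has cop number $O(\sqrt g\log g)$.
\end{cor}

The exponent in Corollary \ref{c:dense} is optimal, since random graphs of logarithmic average degree have cop number $n^{1/2+o(1)}$ \cite{BKL13}.

\section{Topological background}\label{s:top}

Graphs are finite and simple unless we say otherwise, and logarithms are natural. We write $d$ for distance in $G$ and $B(v,r)$ for the ball of radius $r$ about $v$. Diameters of vertex sets are always measured with $d$. The robber's successive positions form a \emph{walk} $a_0,a_1,\ldots$, in which repetitions are allowed, and the cops move once between consecutive positions. We use the following known facts.

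\begin{theorem}\label{t:known}\leavevmode
\begin{enumerate}
\item Connected planar graphs have cop number at most $3$ \textup{\cite{AF84}}.
\item The genus of a graph is the sum of the genera of its blocks \textup{\cite{BHKY62}}.
\item Subdividing every edge the same even number of times does not decrease the cop number \textup{\cite{BI93}}.
\end{enumerate}
\end{theorem}

We also recall from \cite{AF84} how one cop \emph{guards} a geodesic $p_0\ldots p_l$. The \emph{shadow} of a robber at $v$ is $p_i$, where $i=\min\{l,d(p_0,v)\}$. It moves by at most one edge per turn. A cop who walks along the path from $p_0$ reaches the shadow within $l$ moves and can then stay with it. From then on she catches the robber if he is ever on the path.

In a forest of rooted trees, a \emph{root path} is the path from a vertex to its root. The next lemma is a variant of the tree--cotree decomposition \cite{Ep03}, similar to the tripod decompositions of \cite{DJMMUW20}.

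\begin{lemma}\label{l:rooms}
Let $G$ have genus at most $g$, and let $F$ be a spanning forest of $G$ with $N$ rooted trees. There is a family of $O(g+N)$ \emph{rooms}, each a set of at most six root paths, and an assignment of a room $R(v)$ to every vertex $v$, with the following properties. Here $U$ is the set of vertices on the paths of the rooms.
\begin{enumerate}
\item $U$ contains all roots, and every $v\in U$ lies on a path of $R(v)$.
\item On each component of $G-U$ the room $R(v)$ is constant, and all neighbours of the component in $U$ lie on paths of this room.
\item If $N=1$, then $G-U$ is planar.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $G$ has at least three vertices. Join its components by bridges, and embed the result cellularly in an orientable surface of genus $g'\leq g$. Add edges, allowing loops and parallel edges, until all faces are triangles. Let $G^*$ be the dual multigraph without the edges dual to $F$. It has maximum degree at most $3$, and it is connected because a forest does not separate the surface. Fix a spanning tree $\Theta$ of $G^*$. By Euler's formula, $G^*$ has $2g'+N-1$ \emph{extra} edges outside $\Theta$.

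Mark the ends of the extra edges and one triangle at each root. Then mark the branch vertices of the smallest subtree of $\Theta$ containing these triangles. This marks $O(g+N)$ triangles. Deleting them from $G^*$ leaves $O(g+N)$ components, each adjacent to at most two marked triangles. For each marked triangle, the root paths from its corners form a room. For each component $\Gamma$, the root paths from the corners of the marked triangles adjacent to $\Gamma$ form a room. Assigning to each $v\in U$ any room with a path through $v$ gives (i).

For a vertex $v$, let $G^*_v$ consist of the triangles that have $v$ or a descendant of $v$ as a corner. Walking around the subtree of descendants, starting and ending at the edge to the parent of $v$ if there is one, shows that $G^*_v$ is connected in $G^*$. It contains a marked triangle if and only if $v\in U$. Moreover $G^*_u$ meets $G^*_v$ whenever $uv$ is an edge. So all the $G^*_v$ with $v$ in one component of $G-U$ lie in a single $\Gamma$, whose room we assign to these vertices. If $u\in U$ is a neighbour of the component, then $G^*_u$ meets $\Gamma$ and contains a marked triangle, so it contains a marked triangle adjacent to $\Gamma$. The root path from some corner of that triangle passes through $u$. This proves (ii).

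Let $N=1$. The complement of $F$ and the edges dual to extra edges consists of the triangles glued along $\Theta$, so it is an open disc. It remains an open disc as we delete the vertices outside $U$ from $F$, one leaf at a time. The graph $G-U$ is drawn in the final disc.
\end{proof}

\section{Relating the robber's walk to a clock}\label{s:clock}

\subsection{The clock}
Fix a connected graph $G$ and an integer $J\geq2$. Let $b\geq3$ be an absolute integer constant, to be chosen in Lemma \ref{l:apart}, and let $D$ be a positive multiple of $100^{bJ}$. Put
\[
r_j=D/100^j,\qquad \delta=r_{bJ},\qquad q=10^{6J}.
\]
For $1\leq j\leq bJ$ let $\cP_j$ be a partition of $V(G)$ into parts of diameter less than $r_j$. In this section the partitions are arbitrary.

An infinite walk is \emph{restless} if for every time $t$ there is $t'>t$ with $d(a_t,a_{t'})\geq D$. Fix such a walk. For $0<r\leq D$ let $\ex(t,r)$ be the first time $t'>t$ with $d(a_t,a_{t'})\geq r$. Write $\diam[s,t]$ for the diameter of $\{a_s,\ldots,a_t\}$. Let $\sigma_0=0$ and $\sigma_{k+1}=\ex(\sigma_k,D)$, and call $[\sigma_k,\sigma_{k+1})$ the $k$th \emph{epoch}. An epoch lasts at least $D$ moves, and $\diam[\sigma_k,\sigma_{k+1}]\leq2D$.

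There are two kinds of \emph{step of level $j$} from a time $t$. A \emph{ball step} goes to the time $\ex(t,r_j)$. A \emph{part step} goes to the first later time at which the robber is outside the part of $\cP_j$ containing $a_t$. During either step he stays in $B(a_t,r_j)$. We regard epochs as ball steps of level $0$.

\begin{defn}\label{d:clock}
A \emph{random schedule} goes through the levels $j=1,\ldots,bJ$ in order. At level $j$ it makes independent choices until the level ends: end the level with probability $\frac12$, take a ball step with probability $\frac14$, or take a part step with probability $\frac14$. Let $\zeta_k$ be the time at which a random schedule started at $\sigma_k$ finishes. For a set $I$ of times, let
\[
\nu(I)=\sum_{k\geq0}\PP(\zeta_k\in I).
\]
For $i\geq1$, \emph{tick $i$} occurs at the time $\tau_i=\min\{t\mid \nu[0,t]\geq i/q\}$.
\end{defn}

The ticks are not random. Since $\nu[0,t]$ is determined by $a_0,\ldots,a_t$, the cops can recognise each tick when it occurs. By definition, for $i<i'$,
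\begin{equation}\label{e:quantile}
\nu(\tau_i,\tau_{i'})<\frac{i'-i}{q}<\nu[\tau_i,\tau_{i'}].
\end{equation}

\subsection{Regularity of the clock}
Let $m_j$ be the number of steps that the schedule takes at level $j$, so that $\PP(m_j\geq h)=2^{-h}$, and let $L_j=\sum_{l>j}m_lr_l$. If $m_{j+l}<10^lh$ for all $l\geq1$, then $L_j<hr_j/9$. Hence, for integers $h\geq1$,
\begin{equation}\label{e:tail}
\PP(L_j\geq hr_j/9)\leq\sum_{l\geq1}2^{-10^lh}\leq2^{1-10h}.
\end{equation}
Suppose that the time spanned by the levels after $j$ contains $h$ consecutive ball steps of level $j$. A step of level $l>j$ has diameter at most $2r_l<r_j$, so it shares moves with at most two of them. The triangle inequality gives $hr_j\leq4L_j$. Therefore, whatever happened at the levels up to $j$,
\begin{equation}\label{e:span}
\PP(\text{the levels after $j$ span $h$ consecutive ball steps of level $j$})\leq2^{1-10h}.
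\end{equation}

On large scales the clock ticks about $q$ times per epoch.

\begin{lemma}\label{l:epochs}
If $kq<i\leq(k+1)q$, then $\sigma_k\leq\tau_i\leq\sigma_{k+2}$. Consequently, for $i<i'$,
\[
\tau_{i'}-\tau_i\geq\Bigl(\frac{i'-i}q-3\Bigr)D
\qquad\text{and}\qquad
\diam[\tau_i,\tau_{i'}]\leq2\Bigl(\frac{i'-i}q+3\Bigr)D.
\]
\end{lemma}

\begin{proof}
Only $k$ schedules start before $\sigma_k$, so $\nu[0,\sigma_k)\leq k$. By \eqref{e:span} with $j=0$, we have $\nu[0,\sigma_{k+2}]\geq k+2-\sum_{h\geq1}2^{1-10h}>k+1$. The two inequalities follow by counting epochs.
\end{proof}

The key property of $\nu$ is that the clock cannot slow down abruptly.

\begin{lemma}\label{l:doubling}
Let $1\leq j\leq bJ$ and $p\geq1$. If $[s,t]$ does not contain $p$ consecutive ball steps of level $j$, then
\[
\nu[s,t]\leq4^{p+3}\,\nu\bigl(t,\ex(t,3r_j)\bigr).
\]
\end{lemma}

\begin{proof}
It suffices to prove this for the law of each $\zeta_k$. For $u\leq t$, let $h(u)\geq1$ be the number of consecutive ball steps of level $j$ needed to get from $u$ to a time after $t$. Let $\pi_h$ be the probability that level $j$ ends at a time $u\leq t$ with $h(u)=h$. Let $\pi$ be the probability that some step of level $j$ \emph{crosses} $t$, that is, goes from a time at most $t$ to a time after $t$.

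When the schedule is first at level $j$ and at a time $u\leq t$ with $h(u)=h$, it continues with $h$ ball steps with probability $4^{-h}$. So $\pi_h\leq4^h\pi$. Now suppose that level $j$ ends at such a time $u$. At most $p$ of the $h$ ball steps from $u$ begin in $[s,t]$, so the first $h-p-1$ of them end before $s$. If $\zeta_k\geq s$, then the later levels span these steps. By \eqref{e:span},
\[
\PP(\zeta_k\in[s,t])\leq\sum_{h\leq p+1}4^h\pi+\sum_{h>p+1}4^h\pi\,2^{1-10(h-p-1)}\leq4^{p+2}\pi.
\]
On the other hand, after a crossing step there is probability at least $\frac14$ that level $j$ ends at once and $L_j<r_j/9$. The robber then stays within distance $2r_j+r_j/9$ of $a_t$ until $\zeta_k$. Hence $\PP(t<\zeta_k<\ex(t,3r_j))\geq\pi/4$.
\end{proof}

\begin{lemma}\label{l:apart}
If the constant $b$ is large enough, then $\tau_{i+1}-\tau_i\geq10^4\delta$ for all $i$.
\end{lemma}

\begin{proof}
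Let $I_j=[\tau_i,\ex(\tau_i,r_j))$. The interval $I_1$ meets at most two epochs, so $\nu(I_1)\leq3$ by \eqref{e:span}. For $3\leq j\leq bJ$, the interval $I_j$ contains no ball step of level $j-1$, and $r_j+3r_{j-1}<r_{j-2}$. Lemma \ref{l:doubling} therefore gives $\nu(I_j)\leq256\,\nu(I_{j-2}\setminus I_j)$, that is, $\nu(I_j)\leq\frac{256}{257}\nu(I_{j-2})$. For large $b$ it follows that $\nu(I_{bJ-2})<1/q$. By \eqref{e:quantile}, $\tau_{i+1}\notin I_{bJ-2}$, and so $\tau_{i+1}-\tau_i\geq r_{bJ-2}$.
\end{proof}

The next lemma is what will give the cops time to walk between predictions.

\begin{lemma}\label{l:regular}
There is an absolute integer constant $A\geq10^4$ such that, whenever $i<i'<i''$ and $i''-i'\leq4(i'-i)/A$, we have
\[
\diam[\tau_{i'},\tau_{i''}]\leq\frac{\tau_{i'}-\tau_i}{10}.
\]
\end{lemma}

\begin{proof}
Let $p=10^4$ and $A=4^{p+4}$, and put $\Delta=\tau_{i'}-\tau_i$. If $\Delta\geq100D$, then by Lemma \ref{l:epochs} the diameter is at most $8(\Delta+3D)/A+6D\leq\Delta/10$.

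Otherwise take the least $j\geq1$ with $60r_j\leq\Delta$. Then $j\leq bJ$ by Lemma \ref{l:apart}, and $\Delta<pr_j$. By Lemma \ref{l:doubling} and \eqref{e:quantile},
\[
\nu\bigl(\tau_{i'},\ex(\tau_{i'},3r_j)\bigr)\geq\frac{4(i'-i)}{Aq}\geq\frac{i''-i'}q>\nu(\tau_{i'},\tau_{i''}).
\]
So $\tau_{i''}<\ex(\tau_{i'},3r_j)$, and the diameter is at most $6r_j\leq\Delta/10$.
\end{proof}

\section{Strategies against a restless robber}\label{s:strategies}

This section proves the following proposition.

\begin{prop}\label{p:restless}
There are $\eps\in(0,1)$ and $g_0$ with the following property. Let $g\geq g_0$, let $G$ be a connected graph of genus at most $g$, let $o\in V(G)$, and let $D\geq g$ be a power of $100$. Then at most $g^{1-\eps}$ cops have a strategy that no robber can evade along a restless walk visiting $B(o,200D)$ infinitely often.
\end{prop}

With $b$ and $A$ as in Section \ref{s:clock}, define the absolute constants
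\[
u_0=2A(A^2+1),\qquad\gamma=\frac1{2A^2},\qquad K=\frac{1600}\gamma+2.
\]
Let $J=\lfloor\kappa\log g\rfloor$, where $\kappa>0$ is a small constant to be fixed at the end. Constants implied by $O(\cdot)$ never depend on $\kappa$, and $g$ is large in terms of $\kappa$. For small $\kappa$ we have $100^{bJ}\leq g\leq D$, so Section \ref{s:clock} applies. Put
\[
\Lambda=(2K+1000)D,\qquad\rho=r_{J+2}.
\]
Apply Lemma \ref{l:rooms} to a breadth-first search tree rooted at $o$. From now on, $U$, $R(v)$ and the word \emph{room} refer to this application. There are $O(g)$ rooms, and their paths are geodesics starting at $o$.

\subsection{Blocking crowded places}
A room is \emph{near} a vertex $v$ if one of its paths meets $B(v,3\rho)$. A vertex of $B(o,\Lambda)$ is \emph{crowded} if more than $\sqrt g$ rooms are near it. Let $X$ be a maximal set of crowded vertices at pairwise distances greater than $7\rho$, so that every crowded vertex is within $7\rho$ of $X$. A geodesic from $o$ passes within $3\rho$ of only $O(\Lambda/\rho)$ vertices of $X$. Double counting gives $|X|=O(100^J\sqrt g)$, and so $|X|\leq g$ for small $\kappa$.

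\begin{defn}
A tick $i>u_0$ is \emph{quiet} if $\diam[\tau_{i-u_0},\tau_i]\leq2\rho$ and the robber is at distance more than $10\rho$ from $X$ throughout $[\tau_{i-u_0},\tau_i]$.
\end{defn}

To force many quiet ticks we use the random partitions of Calinescu, Karloff and Rabani \cite{CKR05}, as analysed by Fakcharoenphol, Rao and Talwar \cite{FRT04}. A set is \emph{split} if it meets two parts.

\begin{lemma}\label{l:ckr}
For every $r>0$ there is a random partition of $V(G)$ into parts of diameter less than $r$ such that, for all $x\in X$ and $0<s\leq r/16$,
\[
\PP\bigl(B(x,s)\text{ is split}\bigr)\leq\frac{16s}r\log\frac{|X\cap B(x,r)|}{|X\cap B(x,r/100)|}.
\]
\end{lemma}

\begin{proof}
Choose $r'\in[r/8,r/4]$ and an ordering of $X$, uniformly and independently. Assign each vertex to the first member of $X$ within distance $r'$ of it. Unassigned vertices become singletons.

List $X$ as $x_1,x_2,\ldots$ by increasing distance from $x$. Suppose that $B(x,s)$ is split, and let $x_l$ come first in the random ordering among the members of $X\cap B(x,r'+s)$. Then $|d(x,x_l)-r'|\leq s$, and $x_l$ precedes $x_1,\ldots,x_{l-1}$. For a given $l$ this has probability at most $16s/(rl)$, and it requires $r/100<d(x,x_l)\leq r$. Now sum over $l$.
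\end{proof}

\begin{lemma}\label{l:block}
There is $\alpha=\alpha(\kappa)>0$ for which one can choose the partitions $\cP_j$ and $O(ge^{-\alpha J})$ \emph{blocked} geodesics with the following property. For every restless walk avoiding the blocked geodesics, every epoch contains at least $q/200$ quiet ticks.
\end{lemma}

\begin{proof}
Choose an integer $\ell\geq1$ so large that
\[
\alpha:=\frac{2^{-\ell-6}}{\ell+1}\geq\frac{32e^2}{\kappa}\,100^{-\ell}.
\]

\emph{The partitions.} For $j>J$, let $\cP_j$ consist of singletons. To define $\cP_J$, let $\Omega$ be the set of vertices within $r_{J+1}$ of $X$. Apply Lemma \ref{l:rooms} to $G[\Omega]$ and a breadth-first search forest with roots $X$. This gives $O(g)$ \emph{short paths}, each a geodesic of $G$ of length at most $r_{J+1}$ with its root in $X$. (There are none if $X$ is empty.) Let $U'$ be their union. The parts of $\cP_J$ are the components of $G[\Omega]-U'$ and singletons. The root path from a vertex of such a component leaves it through one of six short paths, and so ends at one of six roots. The component is connected and covered by six balls of radius $r_{J+1}$, so its diameter is at most $12r_{J+1}+5<r_J$.

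For $j<J$, take $\cP_j$ from Lemma \ref{l:ckr} with $r=r_j$, independently. Call $x\in X$ \emph{chosen} if $\cP_j$ splits $B(x,r_{j+\ell})$ for at least $\alpha J$ values $j<J$. The logarithms telescope, so the probabilities of these independent events sum to at most
\[
16\cdot100^{-\ell}\log g\leq32\cdot100^{-\ell}J/\kappa\leq e^{-2}\alpha J.
\]
If the probabilities of independent events sum to $\mu$, then at least $h$ of them occur with probability at most $(e\mu/h)^h$. Thus $x$ is chosen with probability at most $e^{-\alpha J}$. Block the short paths with chosen roots, and fix an outcome in which there are $O(ge^{-\alpha J})$ of them.

\emph{Good schedules.} Call a level $j\leq J-\ell-2$ of a schedule \emph{sharp} if it consists of a single part step, the next $\ell$ levels are empty, and $\sum_{j+\ell<l<J}m_lr_l<r_{j+\ell}/9$. Call the schedule \emph{good} if
\begin{enumerate}
\item at least $\alpha J$ levels are sharp;
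\item $\sum_{j<J}m_j\leq10J$ and $\sum_{j<J}m_jr_j<D/9$;
\item level $J$ consists of a single part step, the next two levels are empty, and $L_{J+2}<\rho/9$.
\end{enumerate}
Consider the multiples $j\leq J-\ell-2$ of $\ell+1$. Each satisfies the first two conditions for sharpness with probability $2^{-\ell-3}$, independently of the others. The expected number $\mu$ that do is at least $4\alpha J$. By Chebyshev's inequality, at least $\mu/2$ do with probability $1-o(1)$. By \eqref{e:tail} and Markov's inequality, the probability that more than $\mu/4$ of these fail the third condition is at most $2^{-7}$. Similarly, (ii) fails with probability at most $\frac1{10}+2^{-9}$. So (i) and (ii) both hold with probability at least $\frac12$. Condition (iii) is independent of them and has probability at least $\frac1{64}$. A schedule is therefore good with probability at least $\frac1{128}$.

Now fix a restless walk avoiding the blocked geodesics, and run a good schedule from $\sigma_k$. Let $t$ be the time at which level $J$ ends. For each sharp $j$, the step of level $j$ ends with a move between two parts of $\cP_j$, and both ends of this move are within $r_{j+\ell}/9+r_J+1$ of $a_t$. Hence every $x\in X$ with $d(x,a_t)\leq r_{J+1}+1$ is chosen. It follows that neither $a_{t-1}$ nor $a_t$ is in $U'$, as otherwise it would be on a blocked geodesic. These two vertices are adjacent and lie in different parts of $\cP_J$, so one of them is outside $\Omega$. Thus $d(a_t,X)\geq r_{J+1}=100\rho$.

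The interval $[t,\ex(t,\rho))$ contains $\zeta_k$ by (iii), and lies in epoch $k$ by (ii). A tick $i$ is quiet if both $\tau_{i-u_0}$ and $\tau_i$ are in this interval. The time $t$ is determined by the choices made before level $J$, which form a word of length at most $11J$ in three letters. So the good schedules give at most $3^{11J+1}$ intervals, whose union has $\nu$-measure at least $\frac1{128}$. An interval $I$ contains at least $q\nu(I)-1$ ticks. Hence the number of quiet ticks in epoch $k$ is at least
\[
\frac q{128}-(u_0+1)3^{11J+1}\geq\frac q{200},
\]
because $3^{11}<10^6$ and $J$ is large.
\end{proof}

It is essential that the proportion $\frac1{200}$ does not depend on $\kappa$. We fix these partitions, and with them the clock.

\subsection{Predicting a random robber}
We write $H$ for Shannon entropy and $I$ for mutual information. A value of a random variable is \emph{possible} if it has positive probability. The following is Erde's prediction lemma \cite[Section 3]{E26}, stated so that it also controls the intermediate guesses.

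\begin{lemma}\label{l:predict}
Let $O_0,\ldots,O_M$ and $Y_0,\ldots,Y_{M-1}$ be random variables on a finite probability space, where $O_{j+1}$ determines $O_j$. There are \emph{guesses} $\hat Y_j$, each a function of $O_j$, such that with probability at least
\[
\exp\Bigl(-\sum_{j<M}I(Y_j;O_{j+1}\mid O_j)\Bigr)
\]
every $(\hat Y_j,O_{j+1})$ is a possible value of $(Y_j,O_{j+1})$, and every $(\hat Y_{j-1},\hat Y_j)$ is a possible value of $(Y_{j-1},Y_j)$.
\end{lemma}

\begin{proof}
Write $p$ for the conditional distributions of the given variables, chosen arbitrarily when the condition is impossible. With $y_{-1}$ void, consider the distributions
\begin{align*}
Q(o,y)&=p(o_0)\prod_{j<M}p(y_j\mid o_j,y_{j-1})\,p(o_{j+1}\mid o_j),\\
Q'(o,y)&=p(o_0)\prod_{j<M}p(y_j\mid o_j,y_{j-1})\,p(o_{j+1}\mid o_j,y_j).
\end{align*}
By induction on $j$, the triples $(o_j,y_{j-1},y_j)$ and $(o_j,y_j,o_{j+1})$ have their true laws under $Q'$. So the required conditions hold on the support $S$ of $Q'$, and $\mathbb E_{Q'}\log(Q'/Q)=\sum_jI(Y_j;O_{j+1}\mid O_j)$. By Jensen's inequality, $Q(S)=\mathbb E_{Q'}(Q/Q')$ is at least the stated bound.

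Under $Q$, the sequence $(o_j)$ has its true law, and $y_j$ is generated from $o_j$, $y_{j-1}$ and independent randomness. Some fixed outcome of this randomness does at least as well as the average.
\end{proof}

\subsection{Intercepting the robber}
Cut each path of each room, starting from $o$, into consecutive subpaths with $\delta$ vertices, the last possibly shorter. These are the \emph{gates} of the room. The \emph{foot} of a gate is its vertex closest to $o$, and distances to a gate are measured to its foot. A gate is \emph{low} if its foot is in $B(o,\Lambda)$. Each room has $e^{O(J)}$ low gates.

Fix $k>K+2A^4K$. Call a walk \emph{$k$-admissible} if it is restless, avoids the blocked geodesics, and visits $U\cap B(o,600D)$ at some time $t^*$ in epoch $k$. Consider such a walk and the window of ticks
\[
W=\{i\mid (k-K)q<i\leq(k-1)q\}.
\]
By Lemma \ref{l:epochs}, $\sigma_{k-K}\leq\tau_i\leq t^*$ for $i\in W$. Throughout $[\sigma_{k-K},t^*]$ the robber is in $B(o,\Lambda)$.

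Write $R_i=R(a_{\tau_i})$. For $i\in W$, let $y_i$ be a gate of $R_i$ containing the first vertex of $U$ that the robber visits at or after $\tau_i$. Let $x_i$ be a gate of $R_i$ containing the last vertex of $U$ that he visits during $[\sigma_{k-K},\tau_i]$, and let $x_i=y_i$ if there is no such visit. These gates exist by Lemma \ref{l:rooms}, and they are low. Where there is a choice, we take the first gate in a fixed order.

\begin{defn}
The \emph{state} at tick $i\in W$ is $z_i=(R_i,x_i,y_i,h_i)$, where $h_i=\lfloor d(a_{\tau_i},y_i)/\delta\rfloor$. Its \emph{post} $\bar z_i$ is the vertex at distance $\min\{h_i\delta,d(x_i,y_i)\}$ from $y_i$ on a fixed geodesic between the feet of $y_i$ and $x_i$. For $i>(k-1)q$, let $z_i$ be a fixed dummy state with post $o$.
\end{defn}

There are $e^{O(J)}$ states with any given room. A post need not be close to the robber, but it is at least as close as he is to his next gate:
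\begin{equation}\label{e:ahead}
d(\bar z_i,y_i)\leq d(a_{\tau_i},y_i).
\end{equation}

\begin{lemma}\label{l:posts}
For $i\leq i'$ in $W$ we have
\begin{enumerate}
\item $d(\bar z_i,\bar z_{i'})\leq3\diam[\tau_i,\tau_{i'}]+5\delta$;
\item $d(\bar z_i,o)\leq\bigl(4(k-1-i/q)+620\bigr)D\leq2\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=\diam[\tau_i,\tau_{i'}]$. If the robber avoids $U$ during $[\tau_i,\tau_{i'}]$, then the two states have the same room and gates, and $|h_i-h_{i'}|\delta\leq\Delta+\delta$. Otherwise he visits both $y_i$ and $x_{i'}$ in this interval. Then $d(\bar z_i,y_i)\leq\Delta+\delta$ and $d(y_i,x_{i'})\leq\Delta+2\delta$, while
\[
d(x_{i'},\bar z_{i'})=\max\{0,d(x_{i'},y_{i'})-h_{i'}\delta\}\leq d(x_{i'},a_{\tau_{i'}})+\delta\leq\Delta+2\delta.
\]
This proves (i). For (ii), Lemma \ref{l:epochs} gives $\Delta':=\diam[\tau_i,t^*]\leq2(k+2-i/q)D$. The robber visits $y_i$ during $[\tau_i,t^*]$, so $d(\bar z_i,y_i)\leq\Delta'+\delta$ and $d(y_i,o)\leq\Delta'+600D$.
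\end{proof}

Put $i_0=(k-K-2A^4K)q$.

\begin{lemma}\label{l:team}
A team of $g^{1-\gamma/1600}e^{O(J)}$ cops, standing at $o$ at tick $i_0$, has a strategy that catches by time $\sigma_{k+1}$ every robber whose walk is $k$-admissible. Whatever the robber does, they stay in $B(o,4\Lambda)$.
\end{lemma}

\begin{proof}
For $\Delta\geq\delta$, let $\langle\Delta\rangle$ be the largest number of the form $2^l\delta$, with $l$ an integer, that is at most $\min\{\Delta,10\Lambda\}$. It takes $O(J)$ values. The \emph{record} $O_i$ lists the rooms $R_{i'}$ for $i_0\leq i'\leq i$ and the numbers $\langle\tau_{i''}-\tau_{i'}\rangle$ for $i_0\leq i'<i''\leq i$. It is empty for $i<i_0$, and the cops know it at tick $i$. The \emph{transcript} of a $k$-admissible walk consists of $O_{(k-1)q}$ and $(z_i)_{i\in W}$. There are at most $\exp(e^{O(J)})$ transcripts.

We show that, for any nonempty set of transcripts, a single cop can defeat a proportion at least
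\begin{equation}\label{e:proportion}
g^{-1+\gamma/1600}e^{-O(J)}
\end{equation}
of them. Here she \emph{defeats} a transcript if she catches the robber on every $k$-admissible walk with that transcript. The lemma then follows by adding cops one at a time, each aimed at the transcripts that are still undefeated. So fix a set of transcripts and give it the uniform distribution.

\emph{Plans.} Let $M=O(J)$ be the least integer with $A^M\geq Kq$. A \emph{plan} is a pair of integers $(T,\xi)$ with $(k-K)q<T\leq(k-2)q$ and $2A\leq\xi<2A^2$. Given a plan, put
\[
n_{-1}=0,\quad n_j=\xi A^{j+2}\ \ (j\geq0),\qquad e_0=0,\quad e_j=\xi A^j\ \ (j\geq1).
\]
The plan has \emph{stages} $j=M-1,\ldots,0$, in this order. Stage $j$ runs from tick $T-n_j$ to tick $T-n_{j-1}$, and during it the cop will try to walk from $\bar z_{T+e_{j+1}}$ to $\bar z_{T+e_j}$. Note that $T-n_{M-1}>i_0$ and $\bar z_{T+e_M}=o$. Let $\Delta_j$ be the number of moves in stage $j$, and let $\theta_j=\min_{j\leq l<M}\langle\Delta_l\rangle$. We claim that
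\begin{equation}\label{e:intime}
d(\bar z_{T+e_{j+1}},\bar z_{T+e_j})+3\delta\leq\theta_j.
\end{equation}
The left side is at most $5\Lambda$, so it suffices to bound it by $\Delta_l/2$ for each $l\geq j$. Stage $l$ lasts at least $Ae_{l+1}/2$ ticks, and tick $T+e_{j+1}$ comes at most $2e_{l+1}$ ticks after its end. If $T+e_{j+1}\in W$, then Lemmas \ref{l:regular}, \ref{l:posts}(i) and \ref{l:apart} bound the left side by $3\Delta_l/10+8\delta\leq\Delta_l/2$. Otherwise $\bar z_{T+e_{j+1}}=o$ and $e_{j+1}>(k-1)q-T\geq q$. In this case Lemma \ref{l:posts}(ii) bounds the left side by $630De_{j+1}/q$, while $\Delta_l\geq(Ae_{j+1}/(2q)-3)D$ by Lemma \ref{l:epochs}. This proves \eqref{e:intime}.

\emph{The cop.} Apply Lemma \ref{l:predict} to the variables $(z_{T+e_j},\theta_j)$ for $j=M-1,\ldots,0$. The observations are $O_{T-n_{M-1}},\ldots,O_{T-n_0}$, followed by the whole transcript. At the start of each stage the cop computes her guess and walks along a geodesic to its post. After reaching the last post, she walks on to the foot of the gate $y$ of her last guess, and guards that gate. She gives up and returns to $o$ if she sees an impossible record or fails to reach a post within its stage. Thus she stays in $B(o,4\Lambda)$.

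Suppose that the transcript lies in the event of Lemma \ref{l:predict}. Each $\theta_j$ is determined by the next observation, so it is guessed correctly, and so is $z_T$. The first guess is a possible value, as is each pair of consecutive guesses. By \eqref{e:intime}, she therefore reaches each post with $3\delta$ moves to spare. In particular she is at $\bar z_T$ by time $\tau_T-3\delta$. By \eqref{e:ahead}, she guards $y_T$ by time $\tau_T+d(a_{\tau_T},y_T)-2\delta$. The robber visits $y_T$ during $[\tau_T,t^*]$, and this visit is no earlier than $\tau_T+d(a_{\tau_T},y_T)-\delta$. So she defeats the transcript.

The record $O_{T-n_j}$ determines $\theta_{j+1},\ldots,\theta_{M-1}$. The sequence $(\theta_j)$ is monotone, so it has only $e^{O(J)}$ possible values. By the chain rule, $\sum_jH(\theta_j\mid O_{T-n_j})=O(J)$. Since $I(z,\theta;O'\mid O)\leq I(z;O'\mid O)+H(\theta\mid O)$, the proportion that she defeats is at least $\exp(-\mathrm{cost}(T,\xi)-O(J))$, where
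\[
\mathrm{cost}(T,\xi)=H(z_T\mid O_{T-n_0})+\sum_{j=1}^{M-1}I(z_{T+e_j};O_{T-n_{j-1}}\mid O_{T-n_j}).
\]

\emph{Averaging over plans.} Dummy states contribute nothing to the cost. For $i\in W$, let $f_i(0)=0$ and $f_i(u)=H(z_i\mid O_{i-u})$ for $u\geq1$. This function is nondecreasing and at most $H(z_i)$. Fix $\xi$ and sum the cost over $T$. The terms involving $z_i$ are increments of $f_i$ over the intervals
\[
(e_j+n_{j-1},\,e_j+n_j],
\]
with at most one term for each $j$. These intervals are disjoint, and they miss the gaps
\[
\bigl(\xi A^j(A^2+1),\ \xi A^j(A^2+A)\bigr],\qquad j\geq0.
\]
Every $u>u_0$ lies in a gap for some $\xi$. Indeed, write $u=xA^j(A^2+1)$ with $2A<x\leq2A^2$, take $\xi=\lceil x\rceil-1$, and use $1+\frac1{2A}\leq\frac{A^2+A}{A^2+1}$. There are fewer than $1/\gamma$ values of $\xi$. So, on average over $\xi$, the terms involving $z_i$ sum to at most
\begin{equation}\label{e:discount}
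f_i(u_0)+(1-\gamma)\bigl(H(z_i)-f_i(u_0)\bigr)=(1-\gamma)H(z_i)+\gamma f_i(u_0).
\end{equation}

We have $H(z_i)\leq\log g+O(J)$, and it remains to do better for $f_i(u_0)$. Let $E_i$ be the event that $R_i$ is equal to $R_{i-u_0}$, or is near an uncrowded foot of a low gate of $R_{i-u_0}$. Given $O_{i-u_0}$ and $E_i$, there are at most $\sqrt g\,e^{O(J)}$ possibilities for $z_i$. Hence
\begin{equation}\label{e:quiet}
f_i(u_0)\leq\bigl(1-\tfrac12\PP(E_i)\bigr)\log g+O(J).
\end{equation}
Suppose that $i\in W$ is quiet and $i-u_0\in W$. If the robber avoids $U$ during $[\tau_{i-u_0},\tau_i]$, then $R_i=R_{i-u_0}$. Otherwise he visits both $y_{i-u_0}$ and $x_i$ in this interval. The foot of $y_{i-u_0}$ is then more than $9\rho$ from $X$, so it is uncrowded, and it is within $2\rho+\delta\leq3\rho$ of a path of $R_i$. In both cases $E_i$ holds.

By Lemma \ref{l:epochs}, every tick $i$ in the epochs $k-K+3,\ldots,k-2$ has $i\in W$ and $i-u_0\in W$. Lemma \ref{l:block} therefore gives $\sum_{i\in W}\PP(E_i)\geq(K-4)q/200\geq|W|/400$. There are $(K-1)q$ ticks in $W$ and $(K-2)q$ choices of $T$. By \eqref{e:discount} and \eqref{e:quiet}, some plan has cost at most
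\[
\frac{K-1}{K-2}\Bigl(1-\frac\gamma{800}\Bigr)\log g+O(J)\leq\Bigl(1-\frac\gamma{1600}\Bigr)\log g+O(J).
\]
This proves \eqref{e:proportion}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:restless}]
One cop guards each blocked geodesic. We start the clock once they are all in place, with the remaining cops at $o$.

Six cops follow the robber's room. Whenever he enters a component of $G-U$, or starts in one, they return to $o$. Each then takes one path of his room and guards the part of it inside $B(o,200D)$. This takes at most $400D$ moves. Suppose that he is in $B(o,200D)$ at a time $t\geq400D$ and has avoided $U$ during $[t-400D,t]$. Then his shadows on the truncated paths are also his shadows on the whole paths, so the six cops can guard the whole paths from then on. By Lemma \ref{l:rooms} he is confined to a planar component, where three more cops catch him.

So a surviving robber who visits $B(o,200D)$ infinitely often also visits $U\cap B(o,600D)$ infinitely often. If his walk is restless, it is $k$-admissible for infinitely many $k$. It is therefore enough to run the strategy of Lemma \ref{l:team} for every $k>K+2A^4K$. The team for $k$ is not needed before epoch $k-O(1)$. It is released at time $\sigma_{k+1}$, and is back at $o$ within $4\Lambda/D=O(1)$ further epochs. Thus $O(1)$ teams, used in rotation, suffice.

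In total we have used $O(ge^{-\alpha J})+9+g^{1-\gamma/1600}e^{O(J)}$ cops. Fix $\kappa$ so small that the last term is at most $g^{1-\gamma/2000}$. The first term is $O(g^{1-\alpha\kappa})$, so any positive $\eps<\min\{\alpha\kappa,\gamma/2000\}$ will do.
\end{proof}

\section{The fixed-deadline game}\label{s:deadline}

This section prepares the proof of Theorem \ref{t:meyniel} and is independent of Sections \ref{s:clock} and \ref{s:strategies}. The idea is that a cop and a robber move in the same way. If a cop at $u$ does badly against a robber at $v$, then a cop at $v$ does well against a robber at $u$. We express this as an anti-blocking relation in the sense of Fulkerson \cite{F72}.

Let $G=(V,E)$ be connected with $n\geq2$ vertices. Here a \emph{round} is a move of the robber followed by a move of the cops, and $N[v]=B(v,1)$.

\begin{defn}
For $u,v\in V$ and $s\geq0$, define sets of \emph{promises} $\cK_s(u,v)\subseteq[0,1]^V$ by
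\begin{align*}
\cK_0(u,v)&=\{w\in[0,1]^V\mid u=v\text{ or }w(v)=0\},\\
\cK_s(u,v)&=\bigcap_{v'\in N[v]}\conv\bigcup_{u'\in N[u]}\cK_{s-1}(u',v').
\end{align*}
\end{defn}

Informally, a cop at $u$ who faces a robber at $v$ promises to be at $x$ after $s$ rounds with probability $w(x)$, should he go there. Induction on $s$ gives the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:convex} $\cK_s(u,v)$ is compact, convex, and closed under decreasing coordinates within $[0,1]$.
\item\label{P:free} If $d(v,x)>s$, then membership in $\cK_s(u,v)$ does not depend on the value of $w(x)\in[0,1]$.
\item\label{P:unit} If $d(u,x)\leq s$, then $\mathbf 1_{\{x\}}\in\cK_s(u,v)$. Moreover $\cK_s(u,u)=[0,1]^V$.
\end{enumerate}

\begin{lemma}\label{l:duality}
Let $y\in[0,1]^V$ be supported on $B(v,s)$. If $y\cdot w\leq1$ for all $w\in\cK_s(u,v)$, then $y\in\cK_s(v,u)$.
\end{lemma}

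\begin{proof}
We use induction on $s$. The case $s=0$ follows from \ref{P:convex} and \ref{P:unit}. Let $s\geq1$ and suppose that $y\notin\cK_s(v,u)$. Then for some $u'\in N[u]$ the vector $y$ lies outside
\[
\mathcal L=\conv\bigcup_{v'\in N[v]}\cK_{s-1}(v',u').
\]
Let $y'$ agree with $y$ on $B(u',s-1)$ and vanish elsewhere. By \ref{P:free}, $y'\notin\mathcal L$, so there is $w\in\mathbb R^V$ with $w\cdot y'>\max_{z\in\mathcal L}w\cdot z$. By \ref{P:convex}, this inequality survives if we set to zero all negative coordinates of $w$ and all coordinates outside the support of $y'$. By \ref{P:unit}, $\mathcal L$ contains $\mathbf 1_{\{x\}}$ for all $x\in B(v,s)$. So the maximum is positive, and after scaling it to $1$ we have $w\in[0,1]^V$.

Now $w$ is supported on $B(u',s-1)$, and $w\cdot z\leq1$ for all $z\in\cK_{s-1}(v',u')$ and all $v'\in N[v]$. By induction, $w\in\cK_{s-1}(u',v')$ for all $v'\in N[v]$. Hence $w\in\cK_s(u,v)$. But $y\cdot w=y'\cdot w>1$, a contradiction.
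\end{proof}

The next proof uses the factorisation for anti-blocking pairs of Csisz\'ar, K\"orner, Lov\'asz, Marton and Simonyi \cite{CKLMS90}.

\begin{lemma}\label{l:split}
Let $s\geq\diam G$ and $\emptyset\neq S\subseteq V$. There are sets $S_{uv}\subseteq S$ such that, for all $u,v\in V$,
\[
S_{uv}\cup S_{vu}=S\qquad\text{and}\qquad|S|^{-1/2}\,\mathbf 1_{S_{uv}}\in\cK_s(u,v).
\]
\end{lemma}

\begin{proof}
Put $S_{uu}=S$. For each pair $u\neq v$, taken in one fixed order, let $w\in\cK_s(u,v)$ maximise $\prod_{x\in S}w(x)$. The maximum is positive by \ref{P:unit} and convexity. Differentiating towards any $w'\in\cK_s(u,v)$ gives $\sum_{x\in S}w'(x)/w(x)\leq|S|$. Let $y(x)=1/(|S|w(x))$ on $S$ and $y(x)=0$ elsewhere. Then $y\cdot w'\leq1$ for all such $w'$, and in particular $y\in[0,1]^V$ by \ref{P:unit}. Lemma \ref{l:duality} gives $y\in\cK_s(v,u)$. Let $S_{uv}$ and $S_{vu}$ consist of those $x\in S$ with $w(x)\geq|S|^{-1/2}$ and $y(x)\geq|S|^{-1/2}$, respectively.
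\end{proof}

A team \emph{covers} a vertex $x$ at a given round if it plays so that, should the robber be at $x$ at the end of that round, one of its cops is there too. We turn promises into covering by a potential argument in the style of Erd\H os and Selfridge \cite{ES73}.

\begin{lemma}\label{l:cover}
Let $s\geq\diam G$, let $\emptyset\neq S\subseteq V$, and let $k=\lceil16\sqrt{|S|}\log n\rceil$. There are vertices $u_1,\ldots,u_k$ with the following property. For every $v$ there is $S'\subseteq S$ with $|S'|\geq|S|/8$ such that cops at $u_1,\ldots,u_k$, facing a robber at $v$, can cover all of $S'$ exactly $s$ rounds later.
\end{lemma}

\begin{proof}
Take the sets from Lemma \ref{l:split}. Since $|S_{uv}|+|S_{vu}|\geq|S|$, the minimax theorem gives a distribution on vertices $u$ with $\mathbb E|S_{uv}|\geq|S|/2$ for every $v$. Sample $u_1,\ldots,u_k$ independently from it. By Hoeffding's inequality, for each $v$ the bound $\sum_i|S_{u_iv}|\geq k|S|/4$ fails with probability at most $e^{-k/8}\leq n^{-2}$. Fix an outcome in which it holds for all $v$.

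Given $v$, let $S'$ consist of the vertices lying in at least $k/8$ of the sets $S_{u_iv}$. Then $|S'|\geq|S|/8$. Give cop $i$ the promise $w_i=|S|^{-1/2}\mathbf 1_{S_{u_iv}}$, so that
\[
\Phi:=\sum_{x\in S'}\prod_{i=1}^k\bigl(1-w_i(x)\bigr)\leq n\exp\Bigl(-\frac k{8\sqrt{|S|}}\Bigr)<1.
\]
Suppose that the robber moves to $v'$. By definition, $w_i$ is the expectation of a random promise $w_i'\in\cK_{s-1}(u_i',v')$, where $u_i'\in N[u_i]$ is also random. If these choices are independent for different $i$, then the expected new value of $\Phi$ equals the old one. So the cops can choose moves and new promises that do not increase $\Phi$. They repeat this in every round. If after $s$ rounds the robber were at some $x\in S'$ with no cop there, then every promise would vanish at $x$, giving $\Phi\geq1$.
\end{proof}

\section{Bounds for the cop number}

We first deduce the main theorem from Proposition \ref{p:restless}. A single extra team, which wins on graphs of half the genus, forces the robber to behave as that proposition requires.

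\begin{proof}[Proof of Theorem \ref{t:main}]
We show that, for $g\geq g_0$,
\begin{equation}\label{e:recursion}
c(g)\leq c(\lfloor g/2\rfloor)+g^{1-\eps}.
\end{equation}
Since $c(g_0)$ is finite by Theorem \ref{t:belp}, the theorem then follows by summing a geometric series.

Let $G$ be connected with $g/2<g(G)\leq g$. By Theorem \ref{t:known}(iii) we may first subdivide every edge $200g$ times, which does not change the genus. Let $r$ be the least integer such that some ball $B(o,r)$ induces a graph of genus greater than $g/2$. Balls of radius $200g$ induce trees, so $r>200g$. Let $D$ be the power of $100$ with $2D\leq r<200D$. Then $D\geq g$.

Every ball of radius $r-1$ induces a connected graph of genus at most $g/2$. So does every component of $G-B(o,r)$, by Theorem \ref{t:known}(ii). A team of $c(\lfloor g/2\rfloor)$ cops keeps one of these subgraphs as its \emph{arena}. At the start, and whenever the robber leaves the arena, they choose a new one. If he is in $B(o,r)$, they choose the ball of radius $r-1$ about him. Otherwise they choose his component of $G-B(o,r)$. They then walk to the arena and play a winning strategy in it.

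A robber who is never caught leaves infinitely many arenas, and every arena of the second kind is followed by one of the first kind. So infinitely often he is in $B(o,r)\subseteq B(o,200D)$ and afterwards moves to distance $r\geq2D$ from where he was. In particular his walk is restless. The cops of Proposition \ref{p:restless}, playing at the same time, rule this out. This proves \eqref{e:recursion}.
\end{proof}

For the second theorem, several teams share one deadline, and each is placed once it is known which vertices the earlier teams cover.

\begin{proof}[Proof of Theorem \ref{t:meyniel}]
Let $D=\diam G$ and $m=\lceil8\log n\rceil$. The deadline is round $(m+1)D$. Put $S_1=V$. For $j=1,\ldots,m$, suppose that $S_j$ is nonempty and known after round $(j-1)D$. Apply Lemma \ref{l:cover} with $S=S_j$ and $s=(m+1-j)D$. Team $j$ walks to the resulting vertices and is in place at the end of round $jD$. The robber's position at that moment determines a set $S_j'$, which the team goes on to cover at the deadline. Put $S_{j+1}=S_j\setminus S_j'$.

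We have $|S_j|\leq(7/8)^{j-1}n$, so after at most $m$ teams nothing is left. Every vertex is then covered at the deadline, and the robber is caught. The number of cops is at most
\[
\sum_{j=1}^m\Bigl(16\sqrt{(7/8)^{j-1}n}\,\log n+1\Bigr)=O(\sqrt n\log n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dense}]
Euler's formula gives $7n/2\leq|E(G)|\leq3n+6g-6$, so $n\leq12g$. Now apply Theorem \ref{t:meyniel}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF84} M.~Aigner and M.~Fromme, \emph{A game of cops and robbers}, Discrete Appl. Math. 8 (1984), 1--12.

\bibitem{BHKY62} J.~Battle, F.~Harary, Y.~Kodama and J.~W.~T.~Youngs, \emph{Additivity of the genus of a graph}, Bull. Amer. Math. Soc. 68 (1962), 565--568.

\bibitem{BI93} A.~Berarducci and B.~Intrigila, \emph{On the cop number of a graph}, Adv. in Appl. Math. 14 (1993), 389--403.

\bibitem{BKL13} B.~Bollob\'as, G.~Kun and I.~Leader, \emph{Cops and robbers in a random graph}, J. Combin. Theory Ser. B 103 (2013), 226--236.

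\bibitem{BM20} A.~Bonato and B.~Mohar, \emph{Topological directions in cops and robbers}, J. Comb. 11 (2020), 47--64.

\bibitem{BEHJMR26} P.~Bose, L.~Esperet, J.~Hodor, G.~Joret, P.~Micek and C.~Rambaud, \emph{Cops and robber in graphs with bounded vertex cover number}, arXiv:2602.07435.

\bibitem{BELP21} N.~Bowler, J.~Erde, F.~Lehner and M.~Pitz, \emph{Bounding the cop number of a graph by its genus}, SIAM J. Discrete Math. 35 (2021), 2459--2489.

\bibitem{CKR05} G.~Calinescu, H.~Karloff and Y.~Rabani, \emph{Approximation algorithms for the 0-extension problem}, SIAM J. Comput. 34 (2005), 358--372.

\bibitem{CFJT14} N.~E.~Clarke, S.~Fiorini, G.~Joret and D.~O.~Theis, \emph{A note on the cops and robber game on graphs embedded in non-orientable surfaces}, Graphs Combin. 30 (2014), 119--124.

\bibitem{CKLMS90} I.~Csisz\'ar, J.~K\"orner, L.~Lov\'asz, K.~Marton and G.~Simonyi, \emph{Entropy splitting for antiblocking corners and perfect graphs}, Combinatorica 10 (1990), 27--40.

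\bibitem{DJMMUW20} V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin, T.~Ueckerdt and D.~R.~Wood, \emph{Planar graphs have bounded queue-number}, J. ACM 67 (2020), Article 22.

\bibitem{Ep03} D.~Eppstein, \emph{Dynamic generators of topologically embedded graphs}, Proc. SODA 2003, 599--608.

\bibitem{E26} J.~Erde, \emph{A proof of the weak Meyniel conjecture}, arXiv:2611.36721.

\bibitem{EL21} J.~Erde and F.~Lehner, \emph{Improved bounds on the cop number of a graph drawn on a surface}, in: Extended Abstracts EuroComb 2021, Birkh\"auser, 2021.

\bibitem{ES73} P.~Erd\H os and J.~L.~Selfridge, \emph{On a combinatorial game}, J. Combin. Theory Ser. A 14 (1973), 298--301.

\bibitem{FRT04} J.~Fakcharoenphol, S.~Rao and K.~Talwar, \emph{A tight bound on approximating arbitrary metrics by tree metrics}, J. Comput. System Sci. 69 (2004), 485--497.

\bibitem{FKL12} A.~Frieze, M.~Krivelevich and P.-S.~Loh, \emph{Variations on cops and robbers}, J. Graph Theory 69 (2012), 383--402.

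\bibitem{F72} D.~R.~Fulkerson, \emph{Anti-blocking polyhedra}, J. Combin. Theory Ser. B 12 (1972), 50--71.

\bibitem{L21} F.~Lehner, \emph{On the cop number of toroidal graphs}, J. Combin. Theory Ser. B 151 (2021), 250--262.

\bibitem{LP12} L.~Lu and X.~Peng, \emph{On Meyniel's conjecture of the cop number}, J. Graph Theory 71 (2012), 192--205.

\bibitem{M08} B.~Mohar, \emph{Notes on cops and robber game on graphs}, arXiv:1710.11281.

\bibitem{NW83} R.~Nowakowski and P.~Winkler, \emph{Vertex-to-vertex pursuit in a graph}, Discrete Math. 43 (1983), 235--239.

\bibitem{Q78} A.~Quilliot, \emph{Jeux et points fixes sur les graphes}, Th\`ese de 3\`eme cycle, Universit\'e de Paris VI, 1978.

\bibitem{Q85} A.~Quilliot, \emph{A short note about pursuit games played on a graph with a given genus}, J. Combin. Theory Ser. B 38 (1985), 89--92.

\bibitem{S01} B.~S.~W.~Schr\"oder, \emph{The copnumber of a graph is bounded by $\lfloor\frac32\,\mathrm{genus}(G)\rfloor+3$}, in: Categorical Perspectives, Birkh\"auser, 2001, 243--263.

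\bibitem{SS11} A.~Scott and B.~Sudakov, \emph{A bound for the cops and robbers problem}, SIAM J. Discrete Math. 25 (2011), 1438--1442.

\end{thebibliography}

\end{document}
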